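\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\renewcommand{\k}{\Bbbk}
\newcommand{\wB}{\widetilde{B}}
\newcommand{\wX}{\widetilde{X}}
\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\surj}{\twoheadrightarrow}
\DeclareMathOperator{\FP}{FP}
\DeclareMathOperator{\FL}{FL}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\In}{In}

\begin{document}

\title[Periodic toric complexes]{Periodic toric complexes,
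virtual fibering, and duality groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A map from a finite flag complex to the circle determines a periodic
flag complex $L$, and hence an extension $A_L\rtimes\Z$ of a right-angled
Artin group. We compute the twisted homology of these groups, and deduce
that the virtual fibering theorems of Kielak and Fisher have no integral
counterpart. For each $m\ge2$, we find a compact special group which maps
onto $\Z$ with kernel of type $\FP$ over every field, although none of its
finite-index subgroups maps onto $\Z$ with kernel of type $\FP_m$ over $\Z$.
The construction also yields, in each dimension $n\ge3$, a duality group
whose dualizing module is not free abelian. For $n=3$, this group can be
taken word-hyperbolic. Finally, we obtain a group of type F of cohomological
dimension $3$ over $\Q$, and $2$ over every finite field.
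\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\label{sect:intro}

This paper is concerned with how much of the integral homology theory of a
group can be seen with coefficients in fields. Our main goal is to decide
whether fields detect virtual fibering in the class of RFRS groups. Our
second goal, reached with the same examples, is to decide whether the
dualizing module of a duality group has to be free abelian. Both answers are
negative.

\subsection{Virtual fibering}
\label{intro:fib}

Say that a group \emph{virtually fibers} with kernel of a given type if some
finite-index subgroup maps onto $\Z$ with kernel of that type.
Agol \cite{Ag} introduced the class of RFRS groups in order to prove virtual
fibering for $3$-manifolds. Compact special groups, in the sense of Haglund
and Wise \cite{HW}, are virtually RFRS.

Kielak \cite{Ki} proved that an infinite, finitely generated, virtually RFRS
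group virtually fibers with finitely generated kernel precisely when its first
$\ell^2$-Betti number vanishes. Fisher \cite{Fi} extended this to all degrees
and all fields $\k$: a non-trivial RFRS group of type $\FP_m(\k)$ virtually
fibers with kernel of type $\FP_m(\k)$ precisely when its $\ell^2$-Betti
numbers over $\k$ vanish up to degree $m$. These numbers depend on the
characteristic, and the ones in positive characteristic give obstructions of
their own; see Avramidi, Okun, and Schreve \cite{AOS1,AOS2}. For RFRS
Poincar\'e duality groups, Fisher, Italiano, and Kielak \cite{FIK} showed that
vanishing over all fields gives a virtual fiber satisfying duality over every
field.

Topological applications need finiteness over $\Z$, and so this body of work
leads to the following problem.

\smallskip
\noindent\emph{Suppose an RFRS group of type} F \emph{virtually fibers with
kernel of type $\FP_m(\k)$, for every field $\k$. Does it virtually fiber with
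kernel of type $\FP_m(\Z)$?}
\smallskip

The answer is yes for $m=1$. It is also yes for right-angled Artin groups,
by \cite{BB} and \cite{AOS1}; see Fisher, Hughes, and Leary \cite{FHL} for
related results on Artin kernels. R.~Kropholler \cite{Kr} constructed groups
of type $\FP_2$ over every field but not over $\Z$. That does not decide the
problem, in which one is free to change both the finite-index subgroup and the
map to $\Z$. We know of no earlier answer for any $m\ge2$.

In Theorem \ref{thm:fiber}, we show that the answer is no, for every $m\ge2$.
We construct a compact special group $G_0$ and an epimorphism
$\chi\colon G_0\surj\Z$ such that
\begin{equation}
\label{intro:main}
\begin{gathered}
\text{$\ker(\chi)$ is of type $\FP$ over every field, yet}\\
\text{$G_0$ does not virtually fiber with kernel of type $\FP_m(\Z)$.}
\end{gathered}
\end{equation}
In particular, all $\ell^2$-Betti numbers of $G_0$ vanish, over all fields.
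For $m\ge3$, the kernel of $\chi$ is finitely presented.

\subsection{Toric complexes}
\label{intro:toric}

The method comes from the work of Papadima and Suciu \cite{PS} on the toric
complex $T_L$ of a finite simplicial complex $L$. The equivariant boundary
maps of $T_L$ are those of $L$, with each vertex $v$ weighted by $v-1$.
Weights that act invertibly on the coefficients can be removed by rescaling
the cells \cite[\S5.3]{PS}. Twisted homology of $T_L$ then reduces to
simplicial homology. One outcome in \cite[\S7.2]{PS} is that fields do detect
the $\FP_m$ property of Artin kernels.

We apply this rescaling to an infinite flag complex $L$, on which a group $Q$
acts freely and cocompactly. The resulting groups $A_L\rtimes Q$ are
graph-wreath products, in the terminology of P.~Kropholler and
Martino \cite{KM}. The chain complex of $L$ may now contain any matrix over
$\Z Q$, and rescaling carries that matrix into the homology of $A_L\rtimes Q$
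(Corollary \ref{cor:rescale}). For most of the paper, $Q=\langle t\rangle$ is
infinite cyclic and the matrix is $t-2$. Its cokernel, $\Z[1/2]$, has dimension
at most $1$ over every field, but it is not finitely generated. A non-monic
Alexander polynomial is a classical obstruction to fibering. The point here
is that the obstruction persists in all finite-index subgroups.

\subsection{Duality groups}
\label{intro:duality}

A group $G$ of type $\FP$ is a \emph{duality group} of dimension $n$, in the
sense of Bieri and Eckmann \cite{BE}, if $H^i(G;\Z G)=0$ for $i\ne n$ and the
\emph{dualizing module} $H^n(G;\Z G)$ is torsion-free. The question whether
this module is always free abelian goes back to the beginnings of the theory
\cite{BE,Bi}, and to our knowledge it has remained open. For right-angled
Artin and Coxeter groups, the computations of Brady--Meier \cite{BrM},
Jensen--Meier \cite{JM}, and Davis \cite{D1} express $H^*(G;\Z G)$ through the
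cohomology of finite complexes, and only free dualizing modules occur.

In Theorem \ref{thm:duality}, we construct for each $n\ge3$ a duality group
of type F and dimension $n$ with
\begin{equation}
\label{intro:dual}
H^n(G;\Z G)\cong\bigoplus\nolimits_{\mathbb{N}}\big(\Z[1/2]\oplus\Z\big).
\end{equation}
In Theorem \ref{thm:hyp}, we give a word-hyperbolic duality group of dimension
$3$ whose dualizing module contains $\Z[1/2]$. Among hyperbolic groups, this
dimension is the least possible.

\subsection{Cohomological dimension over fields}
\label{intro:cd}

Bestvina and Mess \cite{BM} found groups of type F with $\cd_\Q<\cd_\Z$, as
finite-index subgroups of Coxeter groups. Such subgroups always satisfy
$\cd_\Q\le\cd_{\F_p}$; see Dranishnikov \cite{Dr1}. In Theorem \ref{thm:cd},
we reverse this inequality at all primes simultaneously: there is a group
$\Pi$ of type F with
\begin{equation}
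\label{intro:cdeq}
\cd_\Q\Pi=3\qquad\text{and}\qquad\cd_{\F_p}\Pi=2\quad\text{for every prime $p$}.
\end{equation}

\subsection{What remains open}

The groups in \eqref{intro:main} are not Poincar\'e duality groups, so we do
not settle the fibering problem for closed aspherical manifolds. Nor do we
settle the duality question in dimension $2$, where it is part of the old
problem of whether $H^2(G;\Z G)$ is free abelian for all finitely presented
$G$; see \cite{GM}.

\section{Periodic toric complexes}
\label{sect:periodic}

In this section we define our groups, write down a finite free resolution
for them, and describe a contractible complex on which they act.

\subsection{The groups}
\label{subsec:groups}

Let $Q$ be a group with a finite classifying complex $B$. Let $K$ be a finite
flag complex, and let $f\colon K\to B$ be a map, which we take to be cellular
on the barycentric subdivision of $K$. Pulling back the universal cover
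$\wB\to B$ gives a $Q$-cover $L\to K$. The complex $L$ is flag and locally
finite, and $Q$ permutes its non-empty simplices freely. We orient these
simplices by means of an ordering of the vertices of $K$, and write
$\abs{\sigma}$ for the number of vertices of $\sigma$.

The right-angled Artin group $A_L$ is generated by the vertices of $L$, with
adjacent vertices commuting. Set
\[
G=G_f=A_L\rtimes Q.
\]
This group is finitely presented: add to a presentation of $Q$ one generator
for each vertex of $K$, and one commutator for each edge. A simplex $\sigma$
of $L$ generates a subgroup $A_\sigma\cong\Z^{\abs{\sigma}}$, and we put
\[
p_\sigma=\prod_{v\in\sigma}(v-1)\in\Z A_\sigma.
\]

Let $X$ be the mapping cylinder of $f$. Its universal cover $\wX$ is
contractible and contains $L$. Write $C_\bullet(f)=C_\bullet(\wX,L)$, so that
\[
C_j(f)=C_j(\wB)\oplus C_{j-1}(L),\qquad
\partial\sigma=f_\#(\sigma)-\partial_L\sigma\quad\text{for $\sigma\in L$}.
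\]
We denote by $H_*(f;V)$ and $H^*(f;V)$ the homology and cohomology of this
complex of left $\Z Q$-modules, with coefficients in $V$. Note that
$H^*(f;\Z Q)=H^*_c(\wX,L)$.

\subsection{Rescaling}
\label{subsec:rescale}

Consider the induced complex $I_\bullet=\Z G\otimes_{\Z Q}C_\bullet(f)$. Let
$R_\bullet\subset I_\bullet$ be the $\Z G$-submodule generated by the cells of
$\wB$ and the elements $c_\sigma=p_\sigma\otimes\sigma$, for
$\emptyset\ne\sigma\in L$.

\begin{prop}
\label{prop:res}
$R_\bullet$ is a subcomplex of $I_\bullet$, and a finite free resolution of
$\Z$ over $\Z G$. Consequently, $G$ is of type \textup{F}.
\end{prop}

\begin{proof}
We have $qc_\sigma=c_{q\sigma}$ for $q\in Q$. Moreover, $p_\sigma$ is not a
zero-divisor in $\Z G$, since $\Z G$ is free over the domain $\Z A_\sigma$.
Hence $R_\bullet$ is free, with one generator for each cell of $B$ and each
non-empty simplex of $K$. For $\sigma=\{v_1,\dots,v_j\}$ with $j\ge2$,
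\[
\partial c_\sigma=p_\sigma\otimes f_\#(\sigma)
-\sum_{r=1}^j(-1)^{r-1}(v_r-1)\,c_{\sigma\setminus\{v_r\}},
\]
while $\partial c_v=(v-1)\otimes f_\#(v)$. Thus $R_\bullet$ is a subcomplex.

Let $T_\bullet$ be the chain complex of the universal cover of the toric
complex $T_L$. It is free over $\Z A_L$ on generators $e_\sigma$, for
$\sigma\in L$ possibly empty, and
$\partial e_\sigma=\sum_r(-1)^{r-1}(v_r-1)e_{\sigma\setminus\{v_r\}}$;
see \cite[\S2.3]{PS}. The toric complex of a finite flag complex is
aspherical. Taking a union over the finite full subcomplexes of $L$, we see
that $T_\bullet$ is a resolution of $\Z$. The action of $Q$ on $L$ makes it a
$\Z G$-complex, with $T_0=\Z G\otimes_{\Z Q}\Z$.

Define $R_\bullet\to T_\bullet$ by
$c_\sigma\mapsto(-1)^{\abs{\sigma}-1}e_\sigma$, and by the augmentation
$C_\bullet(\wB)\to\Z$ on the cells of $\wB$. This is a surjective chain map.
Its kernel is induced from the kernel of that augmentation, and so it is
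acyclic. Therefore $R_\bullet$ is a resolution of $\Z$. A finitely presented
group with a finite free resolution is of type F \cite[VIII.7.1]{Br}.
\end{proof}

The next statement is the periodic form of the rescaling argument of
\cite[\S5.3]{PS}.

\begin{corollary}
\label{cor:rescale}
Let $V$ be a right $\Z G$-module on which $v-1$ acts bijectively, for every
vertex $v$ of $L$. Then $H_*(G;V)\cong H_*(f;V)$.
\end{corollary}

\begin{proof}
The chain map $V\otimes_{\Z G}R_\bullet\to V\otimes_{\Z G}I_\bullet$ is
diagonal. Each diagonal entry is either the identity of $V$ or right
multiplication by some $p_\sigma$, and hence is bijective.
\end{proof}

\subsection{Realizing a matrix}
\label{subsec:matrix}

\begin{lemma}
\label{lem:matrix}
Let $n\ge3$, suppose $\dim B\le n-1$, and let $\varphi$ be a homomorphism
between finitely generated free $\Z Q$-modules. Then $f\colon K\to B$ can be
chosen so that $\dim K\le n-1$ and $C_\bullet(f)$ is chain homotopy equivalent
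to $\varphi$, viewed as a complex in degrees $n$ and $n-1$. If $n\ge4$, we may
also arrange that $L$ is simply connected.
\end{lemma}

\begin{proof}
Wedge onto $B$ one $(n-2)$-sphere for each basis element of the target of
$\varphi$, and let $\rho$ be the retraction onto $B$ that collapses these
spheres. The kernel of $\pi_{n-2}(\rho)$ maps onto the homology of the
$Q$-cover relative to $\wB$, which is the target of $\varphi$. For each basis
element of the source, attach an $(n-1)$-cell along an element of this kernel
that represents its image under $\varphi$.

We obtain a complex $K_0$, to which $\rho$ extends as a retraction
$f_0\colon K_0\to B$. Since $f_0$ is a retraction, $C_\bullet(f_0)$ is
equivalent to the chain complex of the $Q$-cover of $(K_0,B)$, shifted up by
one degree. If $n\ge4$, then $f_0$ is an isomorphism on $\pi_1$. Finally,
replace $K_0$ by a homotopy equivalent simplicial complex of the same
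dimension, and subdivide barycentrically.
\end{proof}

\begin{example}
\label{ex:bs}
Take $Q=\langle t\rangle$, $n=3$, and $\varphi=t-2$. Then $K_0$ is the
presentation complex of the Baumslag--Solitar group
$\langle a,t\mid tat^{-1}=a^2\rangle$, and $f_0\colon K_0\to S^1$ records the
exponent of $t$.
\end{example}

\subsection{A contractible complex}
\label{subsec:Y}

Let $W_L$ be the right-angled Coxeter group obtained from $A_L$ by imposing
the relations $v^2=1$. Let $\Gamma$ stand for either $A_L$ or $W_L$, and let
$\Gamma_\sigma$ be the subgroup generated by a simplex $\sigma$.

Give $\wX$ the cell structure coming from the barycentric subdivision $L'$.
If a point $x$ lies in the open simplex of $L'$ given by a chain
$\sigma_0\subset\dots\subset\sigma_p$, put $\tau(x)=\sigma_0$. If $x\notin L$,
put $\tau(x)=\emptyset$. The function $\tau$ is constant on open cells, and
$\tau(e')\subseteq\tau(e)$ whenever $e$ lies in the boundary of $e'$. Define
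\[
Y(\Gamma)=(\Gamma\times\wX)/\!\sim,\qquad
(\gamma,x)\sim(\gamma',x)\iff\gamma^{-1}\gamma'\in\Gamma_{\tau(x)}.
\]
The group $\Gamma\rtimes Q$ acts cellularly on $Y(\Gamma)$, with quotient $X$.
The stabilizer of $[1,x]$ is $\Gamma_{\tau(x)}$.

\begin{lemma}
\label{lem:Y}
The complex $Y(\Gamma)$ is contractible.
\end{lemma}

\begin{proof}
The copies of $\wB$ in $Y(\Gamma)$ are disjoint contractible subcomplexes.
Collapsing each of them to a point yields the realization of the poset of
cosets $\gamma\Gamma_\sigma$. When $L$ is finite, this is the Davis
realization of a right-angled building, which is contractible \cite{D2}. In
general, it is the increasing union of the realizations attached to the finite
full subcomplexes of $L$.
\end{proof}

\section{Infinite cyclic covers and virtual fibering}
\label{sect:fiber}

Throughout this section, $m\ge2$, $Q=\langle t\rangle$, and $B=S^1$. We choose
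$f$ as in Lemma \ref{lem:matrix}, with $n=m+1$, so that
\begin{equation}
\label{eq:t-2}
C_\bullet(f)\simeq\big(\Z Q\xrightarrow{\;t-2\;}\Z Q\big),
\quad\text{in degrees $m+1$ and $m$}.
\end{equation}
Define $\chi\colon G\surj\Z$ by sending $t$ and all vertices of $L$ to $1$,
and put $N=\ker(\chi)$.

\subsection{Finiteness over fields}

Recall that a group is of type $\FL$ over a ring if the trivial module has a
finite free resolution. This implies type $\FP$.

\begin{prop}
\label{prop:fields}
The group $N$ is of type $\FL$ over every field, and of type $\FP_{m-1}$ over
$\Z$. If $m\ge3$, then $N$ is finitely presented.
\end{prop}

\begin{proof}
Let $P_\bullet=I_\bullet/R_\bullet$. Then $P_0=0$, and for $j\ge1$ the module
$P_j$ is a finite direct sum of modules $\Z G/\Z G\,p_\sigma$ with
$\abs{\sigma}=j$. Grade $\Z G$ by $\chi$. The lowest term of $p_\sigma$ is
$\pm1$, and its highest term is a group element of degree $j$. By division with
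remainder, $\Z G/\Z G\,p_\sigma$ is a free $\Z N$-module of rank $j$.

Thus $P_\bullet$ is a finite free $\Z N$-complex, and
$0\to R_\bullet\to I_\bullet\to P_\bullet\to0$ splits over $\Z N$ in each
degree. It follows that $R_\bullet$ is equivalent over $\Z N$ to the shifted
mapping cone of $I_\bullet\to P_\bullet$, whose terms are $I_j\oplus P_{j+1}$.
In this cone, we may replace $I_\bullet$ by any equivalent complex.

Since $G=N\rtimes Q$, we have $I_\bullet\cong\Z N\otimes_\Z C_\bullet(f)$ as
$\Z N$-complexes. By \eqref{eq:t-2}, $I_\bullet$ is equivalent to a free
complex that vanishes below degree $m$. Hence $N$ is of type $\FP_{m-1}(\Z)$.

Now let $\k$ be a field. As a complex of vector spaces,
$\k\otimes C_\bullet(f)$ is equivalent to its homology. This is
$\k[t^{\pm1}]/(t-2)$, placed in degree $m$. It has dimension $0$ in
characteristic $2$, and dimension $1$ otherwise. So $\k\otimes I_\bullet$ is
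equivalent to a finite free $\k N$-complex, and $N$ is of type $\FL(\k)$.

Finally, suppose $m\ge3$, so that $L$ is simply connected. Let $Y_0$ be the
image of $A_L\times L$ in $Y(A_L)$. We obtain $Y(A_L)$ from $Y_0$ by attaching
copies of $\wX$ along $L$. By Lemma \ref{lem:Y} and the van Kampen theorem,
$Y_0$ is simply connected. The $G$-stabilizer of a cell of $Y_0$ is conjugate
to some $A_\sigma$ with $\sigma\ne\emptyset$, and $\chi$ maps it onto $\Z$.
Therefore $N$ acts on $Y_0$ with finitely many orbits of cells, and with
finitely generated abelian stabilizers. By \cite{Br2}, $N$ is finitely
presented.
\end{proof}

\subsection{Finite-index subgroups}

We now test fibrations against rank one local systems, in the spirit
of \cite{Mi} and \cite{PS2}. We need two results of Bieri and Renz \cite{BR}.
For a group $G'$ of type $\FP_m$, the invariant $\Sigma^m(G';\Z)$ is open in
the character sphere. Moreover, a non-zero homomorphism $\psi\colon G'\to\Z$
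has kernel of type $\FP_m(\Z)$ if and only if both $[\psi]$ and $[-\psi]$ lie
in $\Sigma^m(G';\Z)$.

\begin{prop}
\label{prop:nofiber}
No finite-index subgroup of $G$ maps onto $\Z$ with kernel of type
$\FP_m(\Z)$.
\end{prop}

\begin{proof}
Suppose $\psi\colon G'\surj\Z$ is such a map. After passing to a smaller
subgroup and rescaling $\psi$, we may assume that $G'$ is normal in $G$, of
index $e$. Consider the elements
\begin{equation}
\label{eq:conj}
gx^eg^{-1}\in G',\qquad\text{where $g\in G$, and $x$ is $t$ or a vertex of $L$}.
\end{equation}
They form finitely many conjugacy classes in $G'$, and $\chi$ takes the value
$e$ on each of them. For large $k$, the homomorphism $k\psi+\chi|_{G'}$ is
therefore non-zero on all of them. By \cite{BR}, its kernel is still of type
$\FP_m(\Z)$ once $k$ is large enough. So we may assume that $\psi$ itself is
non-zero on all the elements \eqref{eq:conj}.

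Let $d$ be the order of $t$ in $G/G'$. Then $\psi(t^d)\ne0$, and we may choose
$\lambda\in\C^\times$ with
\[
\lambda^{\psi(t^d)}=2^d.
\]
The number $\lambda$ is not an algebraic unit. In particular, it is not a root
of unity. Let $\C_\lambda$ be the rank one $G'$-module on which $g$ acts by
$\lambda^{\psi(g)}$, and put $V=\C_\lambda\otimes_{\C G'}\C G$.

For a vertex $v$, the eigenvalues of $v^e$ on $V$ are the numbers
$\lambda^{\psi(gv^eg^{-1})}$. None of them equals $1$, so $v-1$ is invertible
on $V$. By Shapiro's lemma, Corollary \ref{cor:rescale}, and \eqref{eq:t-2},
\[
H_m(G';\C_\lambda)\cong H_m(G;V)\cong V/V(t-2).
\]
The vectors $1\otimes t^i$, for $0\le i<d$, span a $t$-invariant subspace of
$V$ on which $t$ has characteristic polynomial $z^d-2^d$. Thus $2$ is an
eigenvalue of $t$, and $H_m(G';\C_\lambda)\ne0$.

Let $N'=\ker(\psi)$. The groups $H_j(N';\Z)$ are finitely generated for
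$j\le m$. Hence the eigenvalues of the monodromy on $H_j(N';\C)$ are algebraic
units, for $j\le m$. On the other hand, since $H_m(G';\C_\lambda)\ne0$, the
Wang sequence of $\psi$ shows that $\lambda$ or $\lambda^{-1}$ is such an
eigenvalue, for $j=m$ or $j=m-1$. This is a contradiction.
\end{proof}

\subsection{A special cube complex}

We use the following result of Haglund and Wise \cite{HW}. If a compact
connected cube complex admits a local isometry to the toric complex of a
finite flag complex, then it is special, and its fundamental group embeds in
the corresponding right-angled Artin group.

\begin{prop}
\label{prop:special}
For some $k\ge1$, the subgroup $G_0=A_L\rtimes\langle t^k\rangle$ of $G$ is the
fundamental group of a compact special cube complex.
\end{prop}

\begin{proof}
Choose an integer-valued function $h$ on the vertices of $L$ with
$h(tv)=h(v)+1$. Choose $r\ge1$ such that $\abs{h(v)-h(w)}\le r$ for all edges
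$\{v,w\}$, and set $k=2r+1$. Let $L_i$ be the full subcomplex on the finite set
of vertices with $i\le h\le i+r$, and let $M_i=L_i\cap L_{i+1}$. Form the cube
complex
\[
\widehat U=\bigcup_{i\in\Z}\big(T_{L_i}\times\{i\}\big)\cup
\big(T_{M_i}\times[i,i+1]\big)\ \subset\ T_L\times\R.
\]
Each vertex of $L$ lies in a set of consecutive $L_i$'s, and each edge lies in
some $L_i$. By the van Kampen theorem, $\pi_1(\widehat U)=A_L$. The element $t$
acts freely on $\widehat U$, by $(x,y)\mapsto(tx,y+1)$. The quotient
$U=\widehat U/\langle t^k\rangle$ is compact, and $\pi_1(U)=G_0$.

Let $\Delta$ be the flag complex on the following graph. Start with the
$1$-skeleton of $L/\langle t^k\rangle$. For each $i\in\Z/k$, add a vertex
$s_i$, and join it to the images of the vertices of $M_i$. Sending the loop $v$
to the image of $v$, and the edge $[i,i+1]$ to $s_i$, defines a cubical map
$U\to T_\Delta$.

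The link of the $i$-th vertex of $U$ is a flag complex. Its vertices are the
germs $v^\pm$ for $v\in L_i$, together with $s_i^+$ and $s_{i-1}^-$. Since
$k>2r$, the complex $L_i$ embeds in $L/\langle t^k\rangle$ as a full
subcomplex. For the same reason, a vertex of $L_i$ becomes adjacent to $s_i$
only if it lies in $M_i$, and to $s_{i-1}$ only if it lies in $M_{i-1}$. The
vertices $s_i$ and $s_{i-1}$ are distinct and not adjacent. Hence the link
embeds as a full subcomplex of the link in $T_\Delta$, and the map is a local
isometry.
\end{proof}

\subsection{The counterexample}

\begin{theorem}
\label{thm:fiber}
For each $m\ge2$, there exist a compact special (hence virtually RFRS) group
$G_0$ and an epimorphism $\chi\colon G_0\surj\Z$ with the following properties.
\begin{enumerate}
\item The kernel of $\chi$ is of type $\FL$ over every field, and of type
$\FP_{m-1}$ over $\Z$. If $m\ge3$, it is finitely presented.
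\item No finite-index subgroup of $G_0$ maps onto $\Z$ with kernel of type
$\FP_m(\Z)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Take $G_0$ from Proposition \ref{prop:special}, and restrict $\chi$ to it. The
kernel has finite index in $N$, so the first claim follows from Proposition
\ref{prop:fields}. The second is Proposition \ref{prop:nofiber}.
\end{proof}

Both properties pass to finite-index subgroups, so there are RFRS examples as
well.

\section{Duality groups}
\label{sect:duality}

We keep $Q=\langle t\rangle$, $B=S^1$, and the matrix $t-2$. To obtain duality,
we need control over the links of $K$. We get it by replacing $K$ with a
skeleton of a manifold.

\subsection{Skeleta of manifolds}
\label{subsec:skeleta}

Fix $n\ge3$. Embed the complex given by Lemma \ref{lem:matrix} for
$\varphi=t-2$ in $\R^{2n-1}$. Let $K^+$ be a triangulated regular
neighborhood, with induced map $f^+\colon K^+\to B$. From now on in this
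section, $K$ is any flag subdivision of the $(n-1)$-skeleton of $K^+$, and $f$
is the restriction of $f^+$. Write $L\subset L^+$ for the $Q$-covers.

\begin{lemma}
\label{lem:skeleton}
With this choice of $f$, the following hold.
\begin{enumerate}
\item \label{sk1} $H^i(f;\Z Q)=0$ for $i\ne n$, and $H^n(f;\Z Q)$ is the direct
sum of $\Z[1/2]$ and a free abelian group.
\item \label{sk2} Let $S$ be a point or a closed simplex of $L$. Then
$H_j(L,L\setminus S)=0$ for $j<n-1$, and the map
$H_{n-1}(L)\to H_{n-1}(L,L\setminus S)$ is onto.
\end{enumerate}
\end{lemma}

\begin{proof}
\eqref{sk1} The cohomology $H^*(f^+;\Z Q)$ is
$\Z Q/(t-2)\cong\Z[1/2]$, concentrated in degree $n$. With $\Z Q$ coefficients,
there is an exact sequence
\[
H^{i-1}(K^+,K)\to H^i(f^+)\to H^i(f)\to H^i(K^+,K).
\]
The group $H^i(K^+,K;\Z Q)$ vanishes for $i<n$. For $i=n$, it is a subgroup of
the free abelian group of $n$-cochains. Since $\dim X=n$, the claim follows.

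\eqref{sk2} The pair $(L^+,L)$ is $(n-1)$-connected. So is
$(L^+,L^+\setminus S)$, by general position, as $\dim S\le n-1$ and $L^+$ is a
manifold of dimension $2n-1$.

The pair $(L^+\setminus S,L\setminus S)$ is also $(n-1)$-connected. Indeed,
take a map of a disk of dimension at most $n-1$ into $L^+\setminus S$. Push it
out of the simplices $\sigma$ of $L^+$ of dimension at least $n$, from the top
dimension down, by radial projection from an interior point $y\in\sigma$. If
$\sigma$ meets $S$, then $\sigma\cap S$ is a convex subset of $\partial\sigma$.
In that case, choose $y$ so close to $\sigma\cap S$ that the cone from $y$ over
$\sigma\cap S$ misses the image of the disk. The homotopy then avoids $S$.

It follows that $H_j(L^+,L\setminus S)=0$ for $j\le n-1$. By the exact sequence
of the triple, $H_{j+1}(L^+,L)\to H_j(L,L\setminus S)$ is onto for $j\le n-1$.
The source vanishes for $j<n-1$, and the map factors through $H_j(L)$.
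\end{proof}

\subsection{The dualizing module}

The spectral sequence below is the one used for finite $L$ by Davis and
Okun \cite{DO}; compare \cite{JM}. Only its bottom row is affected by
periodicity.

\begin{theorem}
\label{thm:duality}
For each $n\ge3$, the group $G=A_L\rtimes\Z$ is a duality group of type
\textup{F} and dimension $n$. As an abelian group, its dualizing module is
isomorphic to $\bigoplus_{\mathbb N}(\Z[1/2]\oplus\Z)$. In particular, it is
not free abelian.
\end{theorem}

\begin{proof}
The group $G$ is of type F, by Proposition \ref{prop:res}. Its action on the
contractible complex $Y(A_L)$ gives a spectral sequence \cite[VII.7]{Br}
\[
E_1^{p,q}=\bigoplus_{e}H^q(A_{\tau(e)};\Z G)\ \Longrightarrow\ H^{p+q}(G;\Z G),
\]
where $e$ runs through lifts to $\wX$ of the $p$-cells of $X$. The group
$H^q(A_\tau;\Z G)$ vanishes unless $q=\abs{\tau}$, in which case it is the free
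abelian group $\Z[A_\tau\backslash G]$. Hence $d_1$ only relates cells with the
same value of $\tau$.

The cells with $\tau(e)=\emptyset$ are those of $(\wX,L)$. For
$\tau\ne\emptyset$, the cells with $\tau(e)=\tau$ are those of the cone on the
subdivided link of $\tau$, relative to its base. Therefore
\begin{align*}
E_2^{p,0}&=H^p(f;\Z Q)\otimes_{\Z Q}\Z G,\\
E_2^{p,q}&=\bigoplus_{\tau\in L/Q,\ \abs{\tau}=q}
\widetilde H^{p-1}(\lk\tau)\otimes\Z[A_\tau\backslash G]\qquad(q\ge1).
\end{align*}

Apply Lemma \ref{lem:skeleton}\eqref{sk2} to an interior point of $\tau$. It
shows that $\lk\tau$ has no reduced homology below degree $n-1-q$. The
dimension of $\lk\tau$ is at most $n-1-q$. So its reduced cohomology is free
abelian and concentrated in that degree. Together with Lemma
\ref{lem:skeleton}\eqref{sk1}, this shows that $E_2^{p,q}=0$ unless $p+q=n$.

Thus $H^i(G;\Z G)=0$ for $i\ne n$, and $H^n(G;\Z G)$ contains $E_2^{n,0}$ as a
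subgroup with free abelian quotient. This quotient has infinite rank, because
of the simplices with $\abs{\tau}=n$. Finally, $E_2^{n,0}$ is a direct sum of
countably many copies of $H^n(f;\Z Q)$, one for each coset of $Q$ in $G$.
\end{proof}

\section{Coxeter quotients}
\label{sect:cox}

We return to an arbitrary map $f\colon K\to B$, and replace $A_L$ by $W=W_L$.
Map $W\rtimes Q$ to the $\F_2$-vector space on the vertices of $K$, by killing
$Q$ and sending each vertex of $L$ to its image. Let $\Pi_f$ be the kernel. It
has finite index, contains $Q$, and meets each $W_\sigma$ trivially. Hence
$\Pi_f$ acts freely and cocompactly on $Y(W)$, and so it has a finite
classifying complex of dimension $\dim X$.

\subsection{Cohomology with group ring coefficients}

For $w\in W$, let $\In(w)$ be the set of vertices $v$ with $\ell(wv)<\ell(w)$,
where $\ell$ denotes word length. This set is a simplex of $L$. Let $L^w$ be
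the full subcomplex of $L'$ spanned by the barycenters of the simplices not
contained in $\In(w)$. It is a deformation retract of the complement in $L$ of
the closed simplex $\In(w)$. For $w=1$, it is all of $L$.

The next formula is due to Davis \cite{D1} in the case of a compact chamber.
The basis used in the proof comes from \cite{DDJO}.

\begin{prop}
\label{prop:davis}
For $\k=\Z$ or a field,
$H^*(\Pi_f;\k\Pi_f)\cong\bigoplus_{w\in W}H^*_c(\wX,L^w;\k)$.
\end{prop}

\begin{proof}
The left side is $H^*_c(Y(W);\k)$. A finite cochain on $Y(W)$ assigns to each
cell $e$ of $\wX$ a finitely supported function $W\to\k$ which is right
invariant under $W_{\tau(e)}$, and which is zero for almost all $e$. The
coboundary is that of $\wX$.

Let $b_w$ be the characteristic function of $wW_{\In(w)}$, a coset whose
longest element is $w$. For a simplex $\tau$, every coset of $W_\tau$ has a
unique longest element $w$, characterized by $\In(w)\supseteq\tau$. By
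induction on length, the functions $b_w$ with $\In(w)\supseteq\tau$ form a
basis of the finitely supported, right $W_\tau$-invariant functions.

Hence the cochain complex splits as a direct sum over $w\in W$. The summand of
$w$ is spanned by the cells $e$ with $\tau(e)\subseteq\In(w)$, that is, by the
cells outside $L^w$.
\end{proof}

\subsection{A hyperbolic duality group}

A flag complex has \emph{no squares} if each of its $4$-cycles has a diagonal.
Every $2$-dimensional simplicial complex has a flag subdivision with no
squares, by Dranishnikov \cite{Dr2}.

\begin{lemma}
\label{lem:hyp}
If $K$ has no squares and $Q$ is word-hyperbolic, then so is $\Pi_f$.
\end{lemma}

\begin{proof}
The cover $L$ has no squares either. Let $\Sigma$ be the Davis cube complex of
$W$. Its $1$-skeleton is the Cayley graph of $W$, and its vertex links are
copies of $L$. By Gromov's criterion \cite[Appendix I.6]{D3}, $\Sigma$ carries
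a piecewise hyperbolic $\mathrm{CAT}(-1)$ metric with finitely many shapes of
cells. So its $1$-skeleton is a hyperbolic graph.

Each edge of $\Sigma$ lies in finitely many squares, since $L$ is locally
finite. An embedded loop of length $l$ bounds a disk made of at most $l^2$
squares. Hence each edge lies in finitely many embedded loops of any given
length. In Bowditch's terminology, the graph is fine.

The group $W\rtimes Q$ acts on this graph with finitely many orbits of edges,
with finite edge stabilizers, and with vertex stabilizers conjugate to $Q$. It
is therefore hyperbolic relative to $Q$ \cite{Bow}. A group that is hyperbolic
relative to a hyperbolic subgroup is hyperbolic \cite[Corollary 2.41]{Os}.
\end{proof}

\begin{theorem}
\label{thm:hyp}
There is a torsion-free, word-hyperbolic duality group of dimension $3$ whose
dualizing module has $\Z[1/2]$ as a direct summand.
\end{theorem}

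\begin{proof}
Take $f$ as in \S\ref{subsec:skeleta}, with $n=3$, and with $K$ having no
squares. By Lemma \ref{lem:hyp}, $\Pi_f$ is hyperbolic. We examine the summands
in Proposition \ref{prop:davis}. The summand of $w=1$ is $H^*(f;\Z Q)$. By Lemma
\ref{lem:skeleton}\eqref{sk1}, it is torsion-free, is concentrated in degree
$3$, and has $\Z[1/2]$ as a direct summand.

For $w\ne1$, let $S$ be the closed simplex $\In(w)$. The triple $(\wX,L,L^w)$
gives an exact sequence
\[
H^i(f;\Z Q)\to H^i_c(\wX,L^w)\to H^i(L,L\setminus S)
\xrightarrow{\ \delta\ }H^{i+1}(f;\Z Q).
\]
By Lemma \ref{lem:skeleton}\eqref{sk2}, the cohomology of $(L,L\setminus S)$ is
concentrated in degree $2$. There it is dual to the finitely generated free
abelian group $H_2(L,L\setminus S)$.

By the same lemma, the boundary map from $H_3(\wX,L)\cong H_2(L)$ to
$H_2(L,L\setminus S)$ is onto. Choose a section of it. Evaluating classes of
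$H^3_c(\wX,L)$ on this section gives a left inverse of $\delta$. Hence
$H^*_c(\wX,L^w)$ is concentrated in degree $3$, where it is a direct summand
of the torsion-free group $H^3(f;\Z Q)$. Thus $\Pi_f$ is a duality group of
dimension $3$.
\end{proof}

\begin{remark}
For a hyperbolic group $\Pi$, we have
$H^i(\Pi;\Z\Pi)\cong\check H^{i-1}(\partial\Pi)$ for $i\ge2$ \cite{BM}. So the
boundary of the above group has $\Z[1/2]$ in its second \v{C}ech cohomology.
The boundary of a one-ended hyperbolic group is locally connected
\cite{BM,Sw}, and hence its first \v{C}ech cohomology is free abelian. There is
therefore no hyperbolic example of dimension $2$.
\end{remark}

\subsection{Cohomological dimension}

\begin{lemma}
\label{lem:cd}
Suppose $\dim B\le2$, and let $M$ be a finitely presented right $\Z Q$-module.
Then $f$ can be chosen so that, for every field $\k$, we have $\cd_\k\Pi_f=3$
if $M\otimes\k\ne0$, and $\cd_\k\Pi_f\le2$ otherwise.
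\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:matrix} with $n=3$, and with $\varphi$ dual to a
presentation matrix of $M$. Then $\dim X\le3$ and
$H^3_c(\wX,L;\k)\cong M\otimes\k$. Since $\dim L\le2$, each
$H^3_c(\wX,L^w;\k)$ is a quotient of this group. By Proposition
\ref{prop:davis}, $H^3(\Pi_f;\k\Pi_f)$ is non-zero exactly when $M\otimes\k$
is. For a group of type F, the dimension over $\k$ is the top degree in which
the cohomology with group algebra coefficients is non-zero.
\end{proof}

Taking $Q=\Z$, $M=\Z[1/p]$, and $K$ with no squares, we get a hyperbolic group
with $\cd_\Q=3$ and $\cd_{\F_p}\le2$. To treat all primes at once, we need a
finitely presented module that is a rational vector space.

\begin{theorem}
\label{thm:cd}
There is a group $\Pi$ of type \textup{F} with $\cd_\Q\Pi=3$ and
$\cd_{\F_p}\Pi=2$ for every prime $p$.
\end{theorem}

\begin{proof}
Let $\Phi$ be the free group on $a,g,h,u$, and write $z=g-1$. Let $\Lambda$ be
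the quotient of the ring $\Z\Phi$ by the relations
\[
ha=a(h+1),\qquad 2hz=z,\qquad z+uzu^{-1}=1.
\]

This ring is non-zero. Indeed, let $V=\bigoplus_{j\in\Z}V_j$, with each $V_j$ a
rational vector space of countably infinite dimension. Let $h$ act on $V_j$ by
$j+1/2$, and let $a$ carry $V_j$ isomorphically to $V_{j+1}$. Let $z$ be the
projection onto $V_0$, and let $u$ interchange $V_0$ and
$\bigoplus_{j\ne0}V_j$. Then $a,g,h,u$ are invertible, and the relations hold.

Next, $\Lambda/p\Lambda=0$ for every prime $p$. By the third relation, it is
enough to see that $z=0$ modulo $p$. For $p=2$, this follows from the second
relation. For $p=2j+1$, we have
\[
2h\,a^jz=a^j(2h+2j)z=p\,a^jz,
\]
and $2$, $h$, and $a$ are units modulo $p$. So $\Lambda$ is a non-zero
$\Q$-algebra.

Let $Q=\Phi\times\Phi$ act on $\Z\Phi$ by
$x\cdot(\gamma,\gamma')=\gamma^{-1}x\gamma'$. This is the permutation module on
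the cosets of the finitely generated diagonal subgroup, and its submodules are
the two-sided ideals. Hence $\Lambda$ is a finitely presented $\Z Q$-module.
Apply Lemma \ref{lem:cd} with $M=\Lambda$, and with $B$ a product of two
graphs. The group $\Pi=\Pi_f$ has $\cd_\Q\Pi=3$ and $\cd_{\F_p}\Pi\le2$.
Equality holds, since $\Pi$ contains $Q$, and hence $\Z^2$.
\end{proof}

\end{document}
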